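\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\sm}{\mathsf{m}}
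\newcommand{\eps}{\epsilon}

\begin{document}

\title{Reflection Positivity of the Two-Dimensional Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the correlation functions of Witten's two-dimensional black hole, the $SL(2,\R)/U(1)$ Conformal Field Theory, on the sphere, for fields of arbitrary angular momentum and zero winding. The construction covers the levels $2<k<5/2$, including the critical string level $k=9/4$. We prove that the theory is reflection positive and that its stress-energy tensor generates a unitary representation of two Virasoro algebras of central charge $2+6/(k-2)$. The model is built from two free fields and a Poisson sum of simple poles whose intensity is a multiplicative chaos. Positivity follows from a symmetry exchanging zeros and poles, which we derive from a conformal Ward identity, and from a Markov property of the gauge invariant fields.
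\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main result}

\subsection{Conformal symmetry and unitarity}
A Conformal Field Theory (CFT) on the sphere $\Sigma$ has correlation functions that depend on a Riemannian metric $g$ and obey
\begin{align}
\langle\prod_l V_l(z_l)\rangle_{\psi^*g}&=\langle\prod_l V_l(\psi(z_l))\rangle_{g},\label{diffeo}\\
\langle\prod_l V_l(z_l)\rangle_{e^\sigma g}&=e^{\bc S_L(\sigma,g)-\sum_l\Delta_l\sigma(z_l)}\langle\prod_l V_l(z_l)\rangle_{g}\label{weyl}
\end{align}
for diffeomorphisms $\psi$ and smooth functions $\sigma$. Here $\bc$ is the central charge, $S_L(\sigma,g)=\frac1{96\pi}\int(|\nabla\sigma|_g^2+2K_g\sigma)dv_g$, and $K_g$ is the scalar curvature. Kupiainen and Oikarinen \cite{KO} used these two laws to construct the stress-energy tensor of Liouville theory \cite{DKRV} and to prove all of its Ward identities. Their aim was a unitary representation of the Virasoro algebra.

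Unitarity needs a third property, \emph{reflection positivity}. Liouville theory inherits it from the free field, because the interaction is a real local potential. The representation theory and the bootstrap of that model have since been worked out \cite{GKRV1,GKRV2,BGKRV,BGKRX}.

For sigma models with a curved target the interaction sits in the kinetic term, and this argument is not available. Guillarmou, Kupiainen and Rhodes \cite{GKR} constructed such a model, the $\mathbb H^3$ Wess--Zumino--Witten model, at levels $k>3$. It is not unitary. Its coset by a one-parameter group, the black hole of \cite{Wit,DVV}, has been expected to be unitary since 1991. The relevant coset modules are known to be unitary \cite{DPL}, and the problem of obtaining a Hilbert space from the path integral is discussed in \cite{Gaw1}. To our knowledge, positivity of the correlation functions has not been proven at any level.

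\subsection{Path integrals and the black hole}
The black hole is the sigma model whose target is the cigar, the plane with metric $k|dv|^2/(1+|v|^2)$. Set
\begin{align}\label{param}
\kappa=k-2,\qquad Q=\kappa^{-1/2},\qquad \gamma=2\sqrt\kappa=2/Q .
\end{align}
We recall the formal argument \cite{GK,Gaw1,HS} that motivates our definition. The action $\frac k\pi\int|\bar\partial v|^2/(1+|v|^2)$ results from integrating a gauge field $A$ out of $\frac k\pi\int(|A|^2+|(\bar\partial+A)v|^2)$. Substitute
\[
A=\bar\partial\big(Q\phi-i\rho/\sqrt k\big),\qquad v=e^{-Q\phi+i\rho/\sqrt k}\,u .
\]
Once the Jacobians are included, $\rho$ is a free field and $(\phi,u)$ is the $\mathbb H^3$ model. That is, $\phi$ is a free field with background charge $Q$, and given $\phi$ the field $\bar\partial u$ is a noise with characteristic functional $\exp(-\int|\omega|^2e^{2Q\phi})$.

For $k<3$ the chaos $e^{2Q\phi}$ is supercritical. In this range the model is defined by the dual interaction \cite{GNN}, \cite[Section 3.2.1]{HS}, which replaces the functional above by $\exp(-\int|\omega|^{2\kappa}e^{\gamma\phi})$. This is the characteristic functional of a $2\kappa$-stable noise, so $u$ is a Poisson sum of simple poles. A similar use of stable noise describes the dual phase of multiplicative chaos \cite{BJRV}. Writing $v=e^{-QR+i\Theta}$, the coordinates of the cigar and the primary fields are
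\begin{align}\label{fields}
R=\phi-\sqrt\kappa\,\ln|u|,\qquad \Theta=\arg u+\rho/\sqrt k,\qquad V_{\alpha,n}=e^{\alpha R+in\Theta}\quad(n\in\Z).
\end{align}
Definition \ref{defcorr} makes this rigorous.

\subsection{Main result}
Let $\D$ be the unit disc, $\T=\partial\D$ and $\theta(z)=1/\bar z$. A \emph{state} $A=(g,(z_l,\alpha_l,n_l)_l)$ consists of a smooth metric on $\overline\D$ equal to $|dz|^2/|z|^2$ near $\T$, and of finitely many distinct points $z_l\in\D$ with labels $n_l\in\Z$ and $\alpha_l\in(0,Q)$ such that $\sum\alpha_l>Q$. The metric need not be conformal to $|dz|^2$ away from $\T$. For two states set
\begin{align}\label{form}
(A',A)=\Big\langle\prod_jV_{\alpha_j',-n_j'}(\theta z_j')\prod_lV_{\alpha_l,n_l}(z_l)\Big\rangle_{g\,\cup\,\theta^*g'} .
\end{align}
The following theorem collects Propositions \ref{corr}, \ref{positivity} and \ref{virasoro}.

\begin{theorem}\label{main}
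Let $2<k<5/2$.
\begin{enumerate}
\item If $\alpha_l\in(0,Q)$ and $\sum\alpha_l>2Q$, the correlation functions $\langle\prod_lV_{\alpha_l,n_l}(z_l)\rangle_g$ are finite and continuous at distinct points, and are strictly positive when all $n_l=0$. They satisfy \eqref{diffeo} and \eqref{weyl} with
\[
\bc=2+\frac6{k-2},\qquad\Delta_{\alpha,n}=\frac\alpha2\Big(Q-\frac\alpha2\Big)+\frac{n^2}{4k}.
\]
\item They are reflection positive: $\sum_{i,j}\bar\lambda_i\lambda_j(A_i,A_j)\ge0$ for all states $A_1,\dots,A_m$ and all $\lambda\in\C^m$.
\item In the Hilbert space defined by \eqref{form}, the stress-energy tensor generates from the smeared vertex operators a unitary representation of two commuting Virasoro algebras of central charge $\bc$.
\end{enumerate}
\end{theorem}

The theorem covers all central charges $\bc>14$, in particular the black hole of critical string theory, where $k=9/4$ and $\bc=26$. We do not treat $k\ge5/2$, fields with non-zero winding, or higher genus.

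A Markov field that is invariant under $\theta$ is reflection positive. For $(R,\Theta)$ neither hypothesis is visible in the definition.

First, $\theta$ reverses the orientation. The evident symmetry therefore conjugates $u$ and sends $\Theta$ to $-\Theta$. We undo this sign with a hidden symmetry $u\mapsto1/u$ that fixes $R$. It is the Weyl reflection in the expected $SL(2,\C)$ symmetry of the $\mathbb H^3$ model, and we obtain it from a conformal Ward identity. The link between these two kinds of Ward identities goes back to \cite{RT}.

Second, $(R,\Theta)$ is only a function of the larger field $(\phi,u,\rho)$, and functions of Markov fields are in general not Markov. We truncate the set of poles in a gauge covariant way and take the zeros and poles of $u$ as variables. This substitution is familiar from instanton gases \cite{FFS}, and a related identity, due to Fateev, underlies the derivation of the duality with sine-Liouville theory in \cite{HS}. Three non-local terms appear, with coefficients $-2$, $-\kappa$ and $k$, and they cancel. A uniform absolute continuity estimate then removes the truncation.

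Section \ref{sec:def} defines the model. Section \ref{sec:ward} proves the inversion symmetry and Section \ref{sec:markov} the Markov property. Section \ref{sec:rp} deduces positivity and the Virasoro representation, and Section \ref{sec:prospects} discusses what remains open. The appendix contains a Gaussian change of variables.

\section{Covariant formulation of the black hole}\label{sec:def}

Throughout, $0<\kappa<\frac12$. The oriented sphere $\Sigma$ carries the complex structure determined by $g$, and $\oint$ denotes the average over $\T$.

\subsection{Gaussian Free Field and multiplicative chaos}
Let $X_g$ be the Gaussian Free Field (GFF) with zero mean. Its covariance is $G_g(x,y)=-\ln d_g(x,y)+O(1)$. Let $Z(g)=(v_g(\Sigma)/\det{}'(-\Delta_g))^{1/2}$. We give $\phi=c+X_g$, $c\in\R$, the infinite measure
\begin{align}\label{free}
Z(g)\,e^{-\frac Q{4\pi}\int K_g\phi\,dv_g}\,dc\,d\mathbb P(X_g).
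\end{align}
With $\phi_\eps$ the average over geodesic circles of radius $\eps$, let
\[
M_\phi=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps}dv_g .
\]
We use the following standard facts about $M_{X_g}$ \cite{RV}, \cite[Section 3]{DKRV}. It has no atoms, and the mass of a ball has all negative moments. If $\alpha<\frac2\gamma+\frac\gamma2=Q+\frac\gamma2$, then $\int_{B(z,\delta)}d_g(y,z)^{-\gamma\alpha}M_{X_g}(dy)$ is a.s.\ finite and tends to $0$ in probability as $\delta\to0$, uniformly in $z$.

Fix distinct points $z_1,\dots,z_N$ and weights $\alpha_l\in[0,Q)$ with $\sum\alpha_l>2Q$. Put
\[
\beta_l=\alpha_l/Q\in[0,1),\qquad s=\Big(\sum\alpha_l-2Q\Big)/\gamma>0 ,
\]
so that $2\kappa s=\sum\beta_l-2$ and $N\geq3$. Multiply \eqref{free} by $\prod_l\eps^{\alpha_l^2/2}e^{\alpha_l\phi_\eps(z_l)}$ and let $\eps\to0$. By the Girsanov theorem the result is the law of
\begin{align}\label{shift}
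\phi=c+X_g+H,\qquad H=\sum_l\alpha_lG_g(\cdot,z_l)-\tfrac Q{4\pi}\int G_g(\cdot,y)K_g(y)\,dv_g(y),
\end{align}
under $C_g(z,\alpha)e^{\gamma sc}dc\,d\mathbb P$. The constant $C_g(z,\alpha)$ is positive and continuous in $z$.

\subsection{The field $u$}
Given $\phi$, let $\Pi$ be the Poisson process of tangent vectors $a\in T_y\Sigma$ with intensity
\begin{align}\label{intensity}
M_\phi(dy)\,\frac{d_ga}{|a|_g^{2+2\kappa}},
\end{align}
where $d_ga$ is Lebesgue measure on $(T_y\Sigma,g)$. Since $2\kappa<1$, for any function $w\geq0$
\begin{align}\label{summable}
\int w^{2\kappa}dM_\phi<\infty\quad\Longrightarrow\quad\sum_{(y,a)\in\Pi}|a|_g\,w(y)<\infty\ \text{ a.s.}
\end{align}
Fix a base point $o$. Let $f_a$ be the meromorphic function that vanishes at $o$ and whose only singularity is a pole at $y$, with principal part $dz(a)/(z-z(y))$ in any local coordinate $z$. Define
\begin{align}\label{defu}
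u=\xi+\sum_{(y,a)\in\Pi}f_a ,
\end{align}
where $\xi\in\C$ has Lebesgue measure. Let $\bP$ be the resulting measure on $(\phi,u)$, with $\phi$ as in \eqref{shift}.

As $2\kappa=\gamma\cdot\frac\gamma2$ and $\alpha_l<Q$, the criterion \eqref{summable} shows that \eqref{defu} converges absolutely a.e.\ at each fixed point, including the $z_l$. A change of $o$ translates $\xi$ and does not affect $\bP$.

We also need the restriction of $u$ to a circle. Fix $r,p\in(1,2)$ so close to $1$ that $\eta=r-1/p$ satisfies $2\kappa(1+2\eta)<1$. Let $\caA$ be the Bessel potential space $H^{r,p}(\T)$. It is a Banach algebra, it embeds in $W^{1,1}(\T)$ and in $H^{1/2}(\T)$, and its nowhere vanishing elements are invertible.

\begin{lemma}\label{trace}
Suppose that $g=|dz|^2/|z|^2$ near $\T$ and that no $z_l$ lies on $\T$. Take $o=1$, and let $d(y)=\min(1,d_g(y,\T))$. Then $\|f_a\|_\caA\le C|a|_g\,d(y)^{-1-\eta}$, and $\bP$-a.e.
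\begin{align}\label{tracesum}
\sum_{(y,a)\in\Pi}|a|_g\,d(y)^{-1-2\eta}<\infty .
\end{align}
Hence $u|_\T\in\caA$. Moreover $u$ has a.e.\ no zero on $\T$.
\end{lemma}
\begin{proof}
For $j=1,2$ the $W^{j,p}(\T)$ norm of $1/(z-y)$ is $O(d(y)^{-1-j+1/p})$. Interpolation gives the first bound. Near $\T$ the expectation of $M_\phi$ at fixed $c$ has bounded density. So $d^{-2\kappa(1+2\eta)}$ is $M_\phi$-integrable, and \eqref{summable} applies. Finally, the curve $(u-\xi)(\T)$ has finite length, so it misses $-\xi$ for almost every $\xi$.
\end{proof}

\subsection{Correlation functions}
Since $\gamma=2\kappa Q$, the measure
\[
\bQ=\prod_l|u(z_l)|^{-\beta_l}\,\bP
\]
is invariant under the residual gauge transformations $\mathsf S_t(\phi,u)=(\phi+t,e^{Qt}u)$, $t\in\R$. For an invariant function $F$ set $\overline\bQ(F)=\bQ(\chi F)$, where $\chi\ge0$ is any function with $\int\chi\circ\mathsf S_t\,dt=1$. By Fubini's theorem this does not depend on $\chi$.

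Let $\rho=c'+X_g'$ be an independent GFF whose constant $c'$ is uniform in $\R/2\pi\sqrt k\,\Z$.

\begin{definition}\label{defcorr}
The correlation functions of the black hole are
\[
\langle\prod_lV_{\alpha_l,n_l}(z_l)\rangle_g=\overline\bQ\Big(\prod_l\Big(\frac{u(z_l)}{|u(z_l)|}\Big)^{n_l}\Big)\;Z(g)\lim_{\eps\to0}\E\prod_l\eps^{-\frac{n_l^2}{2k}}e^{\frac{in_l}{\sqrt k}\rho_\eps(z_l)} .
\]
\end{definition}
The last factor is an explicit Gaussian expectation. It vanishes unless $\sum n_l=0$.

To compute the first factor, choose a global conformal coordinate with all $z_l\in\C$ and $o=\infty$, and write $g=e^\sigma|dz|^2$. For $\mu\in\C^N$ put
\[
\omega(y)=\sum_l\frac{\mu_l}{y-z_l},\qquad \caM=e^{-\kappa\sigma}M_{X_g+H},\qquad I(\mu)=\int_\C|\omega|^{2\kappa}d\caM .
\]
Let $S_l=u(z_l)-\xi$ and $e_\mu(S)=\exp(2i\operatorname{Re}\sum\mu_lS_l)$. The exponential formula for Poisson processes gives
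\begin{align}\label{char}
\E[e_\mu(S)\,|\,\phi]=\exp\big(-C_\kappa e^{\gamma c}I(\mu)\big),\qquad C_\kappa>0.
\end{align}
By compactness there are finitely many balls such that, for each $\mu$ with $|\mu|=1$, the function $|\omega|$ exceeds a fixed positive constant on one of them. Hence
\begin{align}\label{lower}
I(\mu)\ge|\mu|^{2\kappa}I_*,
\end{align}
where $I_*$ is a constant times the least $\caM$-mass of these balls. It has all negative moments.

\begin{proposition}\label{corr}
Part (1) of Theorem \ref{main} holds. The first factor in Definition \ref{defcorr} equals
\begin{align}\label{fourier}
\pi^2C_g(z,\alpha)\int_{\C^N}\delta^2\Big(\sum_l\mu_l\Big)\,\E\big[e^{-C_\kappa I(\mu)}\big]\prod_l\frac{\Gamma(1+\frac{|n_l|-\beta_l}2)}{\pi i^{|n_l|}\Gamma(\frac{|n_l|+\beta_l}2)}\Big(\frac{\bar\mu_l}{|\mu_l|}\Big)^{n_l}\frac{d^2\mu_l}{|\mu_l|^{2-\beta_l}} .
\end{align}
\end{proposition}
\begin{proof}
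Choosing $\chi$ to depend only on $c$, we may set $c=0$. The integral \eqref{fourier} converges absolutely. At infinity the expectation decays faster than any power, by \eqref{lower}. At a non-zero point of the hyperplane at most $N-2$ of the $\mu_l$ vanish, and these are independent coordinates with $\beta_l>0$. At the origin we use $\sum\beta_l>2$.

For $n\ge0$ write
\[
|u|^{-\beta}(u/|u|)^n=\Gamma(\tfrac{n+\beta}2)^{-1}\int_0^\infty t^{\frac{n+\beta}2-1}u^ne^{-t|u|^2}dt,
\]
and conjugate this for $n<0$. Apply Fourier inversion and \eqref{char} to the Schwartz functions under the integral, and then integrate over the variables $t$. For $n_l=0$ all terms are positive, so Tonelli's theorem gives \eqref{fourier}, finiteness and strict positivity. Fubini's theorem then gives the general case. Since $I(\mu)$ is continuous in probability in the points $z_l$, dominated convergence gives continuity.

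The construction is intrinsic, so \eqref{diffeo} holds for orientation preserving $\psi$. Reversing the orientation conjugates $u$ and so changes the signs of all the $n_l$. By Proposition \ref{inversion} below, this does not change the correlation function.

Now replace $g$ by $e^\sigma g$. The measure \eqref{free} becomes $e^{(1+6Q^2)S_L(\sigma,g)}$ times its image under $\phi\mapsto\phi-\frac Q2\sigma$. This is the Girsanov computation of \cite[Section 2]{KO} without the potential, and it is valid for every $Q$. The measure $M_\phi$ is then multiplied by $e^{(1+\gamma^2/4-\gamma Q/2)\sigma}=e^{\kappa\sigma}$, so the intensity \eqref{intensity} does not change. The regularized insertions produce the factors $e^{-\Delta_{\alpha_l,n_l}\sigma(z_l)}$. The second factor $Z(g)$ produces $e^{S_L(\sigma,g)}$. This proves \eqref{weyl} with $\bc=2+6Q^2$.
\end{proof}

\begin{remark}
Formula \eqref{fourier} identifies the model with the black hole of the physics literature. The radial integral in $\mu$ yields $\E[I(\mu)^{-s}]$. By \cite{DKRV} this is, up to an explicit factor, a Liouville correlation function at coupling $\gamma$, with weights $\alpha_l+\frac\gamma2$ at the $z_l$ and $-\frac\gamma2$ at the $N-2$ zeros of $\omega\,dy$. Up to normalization and the sign convention for $n$, we obtain the cigar correlation function given by (2.17) and (3.1)--(3.4) of \cite{HS}, with $\beta_l=2(j_l+1)$, zero winding, and the dual Liouville coupling prescribed in Section 3.2.1 there.
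\end{remark}

\section{A Ward identity and the inversion symmetry}\label{sec:ward}

\subsection{The Ward identity}
By the Weyl computation above, a conformal change of metric multiplies the law of $u$ by a constant. In this subsection we take the round metric. With $U(y)=\frac12\ln(1+|y|^2)$ we have
\[
G_g(y,y')=-\ln|y-y'|+U(y)+U(y')+C,\qquad \caM(dy)=h(y):\!e^{\gamma X_g(y)}\!:d^2y,
\]
where $h=C\exp(-4(1-\kappa)U+\gamma\sum\alpha_lG_g(\cdot,z_l))$. By \eqref{param},
\begin{align}\label{dlogh}
\partial\ln h=\gamma^2(s+1)\,\partial U-\sum_l\frac{\beta_l}{y-z_l}.
\end{align}
The function $\Omega(\mu)=\E[I(\mu)^{-s}]$ is homogeneous of degree $2-\sum\beta_l>2-N$. By \eqref{lower} it is locally integrable on $\C^N$.

\begin{lemma}\label{pde}
Let $D=\sum_l(\mu_l\partial_{\mu_l}^2+\beta_l\partial_{\mu_l})$. Then $D\Omega=0$ as a distribution on $\C^N$.
\end{lemma}
\begin{proof}
Let $\varpi=|\omega|^{2\kappa}\caM/I$, a random probability measure. For a vector field $v$ define
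\[
W(v)=\int\Big(\partial v+\kappa v\frac{\omega'}\omega-\sum_l\frac{\beta_lv}{y-z_l}\Big)d\varpi+\kappa(s+1)\iint\frac{v(y)-v(y')}{y-y'}\,\varpi(dy)\varpi(dy').
\]

\emph{Step 1: $D\Omega=s\kappa\,\E[I^{-s}W(1/\omega)]$ on $\C^N\setminus\{0\}$.}
For a linear form $L$ on $\C^N$, the function $|L|^{2\kappa}$ has first derivatives in $L^2_{loc}$ and second derivatives in $L^1_{loc}$, with norms $O(\|L\|^{2\kappa})$. We have $\sum_l\int|y-z_l|^{-2\kappa}d\caM<\infty$ a.s., and $I$ is bounded below by \eqref{lower}. So $I^{-s}\in W^{2,1}_{loc}(\C^N\setminus\{0\})$ and the chain rule applies. With $t_l(y)=1/((y-z_l)\omega(y))$ it gives
\begin{align*}
\partial_{\mu_l}I^{-s}&=-s\kappa I^{-s}\varpi(t_l),\\
\partial_{\mu_l}^2I^{-s}&=s\kappa I^{-s}\big(\kappa(s+1)\varpi(t_l)^2+(1-\kappa)\varpi(t_l^2)\big).
\end{align*}
For $v=1/\omega$, partial fractions give
\[
\sum_l\mu_lt_l(y)t_l(y')=\frac{v(y)-v(y')}{y-y'},\qquad\sum_l\mu_lt_l^2=v'=-v\,\frac{\omega'}\omega .
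\]
Hence $DI^{-s}=s\kappa I^{-s}W(1/\omega)$.

To take expectations we need an integrable bound. Since $|t_l|\le|\mu_l||t_l|^2+|\mu_l|^{-1}$, it is enough to show that $\E[I^{-s}|\mu_l|\varpi(|t_l|^2)]$ is locally integrable on $\C^N\setminus\{0\}$. As $G_g$ is bounded below, the Girsanov theorem gives
\begin{align}\label{firstmoment}
\E[I_*^{-s-1}\caM(dy)]\le Ch(y)\,d^2y ,
\end{align}
and $h$ is integrable because $\beta_l<1$ and $\kappa<\frac12$. We split the integral $\varpi(|t_l|^2)$ in two.

For $y$ near $z_l$ we have $|\mu_lt_l|\le1+C/|\omega|$, and so $|\mu_l||t_l|^2\le C|\mu_l|^{-1}(1+|\omega|^{-2})$. The function $|\mu_l|^{-1}|\omega(y)|^{2\kappa-2}$ is locally integrable in $\mu$, uniformly in such $y$: integrate first over some $\mu_j$ with $j\ne l$. For the other $y$ we have $|t_l|^2|\omega|^{2\kappa}=|y-z_l|^{-2}|\omega|^{2\kappa-2}$. The integral of this over bounded $\mu_l$ is at most $C|y-z_l|^{-2\kappa}\le C$. In both cases \eqref{firstmoment} completes the bound.

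\emph{Step 2: the Ward identity.}
Fix $\mu$ such that all the $\mu_l$ and their sum are non-zero and the zeros of $\omega$ are simple. We claim that
\begin{align}\label{ward}
\E[I^{-s}W(v)]=0
\end{align}
for smooth $v$ with compact support away from the zeros and poles of $\omega$. By dominated convergence we may restrict the integral defining $I$ to a large compact subset of $\C\setminus\{z_1,\dots,z_N\}$. Mollify $X_g$ by a rotation invariant kernel on the sphere, and denote the resulting objects by a subscript $\eps$. The variance of the mollified field is constant. Apply Gaussian integration by parts to
\[
0=\E\Big[I_\eps^{-s-1}\int\partial\big(v|\omega|^{2\kappa}h:\!e^{\gamma X_\eps}\!:\big)\,d^2y\Big].
\]
This gives
\[
\E\Big[I_\eps^{-s}\Big(\varpi_\eps\big(\partial v+v\,\partial\ln(|\omega|^{2\kappa}h)\big)-\gamma^2(s+1)\iint v(y)\partial_yG_\eps(y,y')\,d\varpi_\eps\,d\varpi_\eps\Big)\Big]=0 .
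\]
The kernel $G_\eps$ is a function of the distance, with derivative $O(1/d_g(y,y'))$ uniformly in $\eps$. After symmetrization in $y$ and $y'$, the last integrand is therefore uniformly bounded, and it converges locally uniformly off the diagonal. As $\varpi$ has no atoms, we may let $\eps\to0$. The terms containing $\partial U$ cancel by \eqref{dlogh}. Since $\gamma^2=4\kappa$, what remains is \eqref{ward}.

Now take $v=\chi_\delta/\omega$, where $\chi_\delta$ is a standard cutoff at scale $\delta$ around the zeros of $\omega$, its poles and infinity. The function $1/\omega$ vanishes at the $z_l$ and grows linearly at infinity. So both integrands in $W(v)$ are bounded, uniformly in $\delta$, by
\[
C+C\sum_{x:\,\omega(x)=0}\big(|y-x|^{-2}+|y'-x|^{-2}\big).
\]
By \eqref{firstmoment}, $\E[I^{-s}\varpi(|y-x|^{-2})]<\infty$, because $|y-x|^{2\kappa-2}$ is locally integrable. Dominated convergence gives \eqref{ward} for $v=1/\omega$.

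\emph{Step 3.} It follows that $D\Omega$ is supported at the origin. It is homogeneous of degree $1-\sum\beta_l>-2N$, so it vanishes.
\end{proof}

\subsection{Inversion}

\begin{proposition}\label{inversion}
Under $\bQ$, the vectors $(u(z_l))_l$ and $(1/u(z_l))_l$ have the same law.
\end{proposition}
\begin{proof}
Let $\nu_0$ be the law of $S\in\C^N$ under $e^{\gamma sc}dc\,d\mathbb P$. By \eqref{char} it is a tempered measure whose Fourier transform is a multiple of $\Omega$. It also satisfies
\begin{align}\label{homog}
\nu_0(\Phi(\lambda\,\cdot))=|\lambda|^{2-\sum\beta_l}\nu_0(\Phi),\qquad\lambda\in\C^*.
\end{align}
Put $\caK_0=\sum_l(S_l^2\partial_{S_l}+\beta_lS_l)$. Then $De_\mu=i\caK_0e_\mu$, so Lemma \ref{pde} says that $\nu_0(\caK_0\Phi)=0$ for all Schwartz functions $\Phi$.

Write $u_0=\xi$, $\beta_0=0$ and $u_l=\xi+S_l$. Up to a constant, the law of $(u_0,\dots,u_N)$ under $\bP$ is the Radon measure $\nu=d^2\xi\otimes\nu_0$. Consider
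\[
\caK=\sum_{l=0}^N(u_l^2\partial_{u_l}+\beta_lu_l)=\xi^2\partial_\xi+\xi\sum_{l=1}^N(2S_l\partial_{S_l}+\beta_l)+\caK_0 .
\]
Integrating by parts in $\xi$ and using \eqref{homog}, we get $\nu(\caK\Phi)=0$ for $\Phi\in C_c^\infty(\C^{N+1})$.

Let a M\"obius map $\mathfrak g$ act by $\mathfrak g\cdot\nu=\mathfrak g_*(\prod_l|\mathfrak g'(u_l)|^{\beta_l}\nu)$, with $\mathfrak g$ applied to every coordinate. The measure $\nu$ is fixed by translations, and it does not charge the hyperplanes $\{u_l=\text{const}\}$. Let $\iota(u)=1/u$. The equation $\nu(\caK\Phi)=0$ and its conjugate say that $\iota\cdot\nu$ is locally invariant under diagonal translations on $(\C^*)^{N+1}$. A complex diagonal line meets the coordinate hyperplanes in finitely many points, and these do not disconnect it. So $\iota\cdot\nu$ is invariant under every diagonal translation.

Translations and their conjugates by $\iota$ generate the M\"obius group. Hence $\iota\cdot\nu=\nu$, which means that $\prod|u_l|^{-\beta_l}\nu$ is invariant under $\iota$.
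\end{proof}

\begin{proposition}\label{inversion2}
In the setting of Lemma \ref{trace}, let $R=(\phi-\sqrt\kappa\ln|u|)|_\T$. Under $\bQ$, the triples $(R,u|_\T,(u(z_l))_l)$ and $(R,1/u|_\T,(1/u(z_l))_l)$ have the same law.
\end{proposition}
\begin{proof}
Let $f$ be a trigonometric polynomial with $0<f<1$, and let $m$ be a power of $2$. Add insertions of weight $f(t_j)/m$ at the $m$-th roots of unity $t_j$. We apply Proposition \ref{inversion}, for this larger set of insertions, to the function
\[
\Phi(u)\,\chi\big(\max_j|\ln|u(t_j)||\big).
\]
Here $\chi\in C_c(\R)$ is non-negative. The function $\Phi\geq0$ depends on the values of $u$ at the $z_l$ and at finitely many fixed dyadic roots of unity, and it is continuous with compact support in a power of $\C^*$. We drop the Girsanov constant, which is common to both sides, and let $m\to\infty$.

The new insertions shift $\phi$ by $H_m=\frac1m\sum_jf(t_j)G_g(\cdot,t_j)$. We realize this shift by multiplying each residue $a$ at $y$ by $e^{QH_m(y)}$. Off $\T$ we have $H_m\to\oint fG_g$, and $e^{QH_m}\le Cd^{-\eta}$ for large $m$. By \eqref{tracesum} and dominated convergence, the resulting functions $u$ converge uniformly on $\T$ and at the $z_l$.

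On the support of the test function, $\xi=u(1)$ and all the weights $\prod|u|^{-\beta}$ are bounded. By \eqref{char} and \eqref{lower}, in a coordinate that sends $o$ to infinity, the vector $(u(z_l)-\xi)_{l\le N}$ has density at most $Ce^{-2NQc}$. This bound is uniform in $m$, since $H_m\geq-C$. As $\gamma s+1<2NQ$, dominated convergence also applies to the integral over $c$.

By the Girsanov theorem, the limit of the identity is
\[
\bQ\big(e^{\oint fR}\,\Phi(u)\,\chi(\|\ln|u|\|_{L^\infty(\T)})\big)=\bQ\big(e^{\oint fR}\,\Phi(1/u)\,\chi(\|\ln|u|\|_{L^\infty(\T)})\big)<\infty .
\]
The allowed $f$ fill an open subset of the trigonometric polynomials of each degree. By uniqueness of Laplace transforms we may replace $e^{\oint fR}$ by any non-negative measurable function of $R$. Finally let $\chi\uparrow1$.
\end{proof}

\section{The Markov property}\label{sec:markov}

In this section $g=|dz|^2/|z|^2$ near $\T$. We write $D_1=\D$ and $D_2=\theta\D$. Let $A_i$ denote the data in $D_i$, that is, the metric and the insertions there. We assume that $\alpha_l\in(0,Q)$ and that the weights in each disc sum to more than $Q$.

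\subsection{Cutting the sphere}
Let $\varphi$ and $\varrho$ be the restrictions of $\phi$ and $\rho$ to $\T$. The boundary value of the field \eqref{fields} is
\[
Y=(R,\Theta)=\big(\varphi-\sqrt\kappa\ln|u|,\ \arg u+\varrho/\sqrt k\big).
\]
We regard $\Theta$ as a pair, formed by the winding number $w$ of $u|_\T$ and the distribution $\Theta-wt$ modulo $2\pi$, where $t$ is the angle on $\T$. Thus $Y$ takes values in the Polish space $H^{-1}(\T)\times\Z\times(H^{-1}(\T)/2\pi\Z)$.

Let $P$ denote harmonic extension from $\T$ to both discs. Let $\caE_i$ be the Dirichlet form of $D_i$, and $\caE=\caE_1+\caE_2$. Let $\caE_0(\varphi)$ be the energy of the Euclidean harmonic extension of $\varphi$ to $\D$. The quadratic forms $q_i(\varphi)=\frac1{4\pi}(\caE_i(P\varphi)-\caE_0(\varphi))$ have smooth kernels.

Let $\sm$ be the law of the circle GFF, with covariance $-\ln|z-z'|$, plus a constant with Lebesgue measure. Its formal density is $e^{-\caE_0/2\pi}$. We use the gluing formula for the free field, which follows from its Markov property and the determinant formula of \cite{BFK}; see \cite[Section 5]{GKRV2}. It states that, for $F\geq0$,
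\begin{align}\label{gluing}
Z(g)\int dc\,\E F(c+X_g)=CZ_1Z_2\int\sm(d\varphi)\,e^{-q_1(\varphi)-q_2(\varphi)}\,\E F(P\varphi+X_1+X_2).
\end{align}
Here the $X_i$ are independent Dirichlet GFFs, $Z_i=\det(-\Delta_{D_i})^{-1/2}$ with Dirichlet conditions, and $C$ is universal. Put
\[
\lambda(d\varphi)=e^{-q_1(\varphi)-q_2(\varphi)-\frac Q{4\pi}\int K_gP\varphi\,dv_g}\sm(d\varphi),\qquad\lambda'(d\varrho)=e^{-q_1(\varrho)-q_2(\varrho)}\sm(d\varrho),
\]
where the constant mode of $\varrho$ is taken modulo $2\pi\sqrt k$.

The insertions and the curvature shift $X_i$ by a function that depends only on $A_i$. Let $M_i$ be the chaos of the shifted field. It is a finite measure on $D_i$, and $M_\phi=e^{\gamma P\varphi}M_i$ there. The rescaled residues
\[
b=e^{-QP\varphi(y)}a
\]
therefore form, given $M_i$, a Poisson process $\Pi_i$ with intensity $M_i(dy)\,d_gb/|b|_g^{2+2\kappa}$. The processes $\Pi_1$ and $\Pi_2$ are independent of each other and of $\varphi$.

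We fix the gauge with $\chi(\oint\varphi)$, where $\chi$ is the standard Gaussian density, and define
\begin{gather*}
\bN=\chi\big(\textstyle\oint\varphi\big)\,\lambda(d\varphi)\otimes\lambda'(d\varrho)\otimes d^2\xi\otimes\operatorname{Law}(\Pi_1)\otimes\operatorname{Law}(\Pi_2),\\
\zeta_l=u(z_l)\exp\big(-QP\varphi(z_l)+iP\varrho(z_l)/\sqrt k\big).
\end{gather*}
Insert a bounded function $F(Y)$ under the joint expectation in Definition \ref{defcorr}, and integrate out the Dirichlet parts of $\rho$. By \eqref{gluing},
\begin{align}\label{cut}
\langle F(Y)\prod_lV_{\alpha_l,n_l}(z_l)\rangle_g=C(A_1)C(A_2)\int F(Y)\prod_l|\zeta_l|^{-\beta_l}\Big(\frac{\zeta_l}{|\zeta_l|}\Big)^{n_l}d\bN ,
\end{align}
with constants $C(A_i)>0$. The integral converges absolutely by Proposition \ref{corr}.

For $\eps=(\eps_1,\eps_2)\in[0,1]^2$, keep only the points of $\Pi_i$ with $|b|_g>\eps_i$. Denote the resulting variables by $u^\eps$, $Y^\eps$ and $\zeta^\eps_l$. If both $\eps_i$ are positive, $u^\eps$ is a rational function.

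Our reference measure for $Y$ is $\sm_*=\sm\otimes\sum_{w\in\Z}\sm_w$. Here $\sm_w$ is the law of $wt+\varrho/\sqrt k$ when $\varrho$ is a circle GFF with uniform constant mode.

\subsection{Factorization for finitely many poles}

\begin{proposition}\label{factor}
Let $\eps_1,\eps_2>0$, and let $F_i\ge0$ be a function of the $\zeta_l^\eps$ with $z_l\in D_i$. The law of $Y^\eps$ under $F_1F_2\,\bN$ has the form $\Psi_1\Psi_2\,\sm_*$, where the function $\Psi_i$, with values in $[0,\infty]$, depends only on $(A_i,F_i,\eps_i)$.
\end{proposition}
\begin{proof}
We write $u$ for $u^\eps$. The law of the truncated process $\Pi_i$ has a density $J_i$ with respect to $\sum_n\frac1{n!}\prod_{j\le n}dv_g(y_j)\,d_gb_j/|b_j|_g^2$. Indeed, $M_i$ has no atoms, and its moment measures are absolutely continuous off the diagonals. The density $J_i$ depends only on $A_i$, $\eps_i$ and the pairs $(y_j,|b_j|_g)$.

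Since $d_gb/|b|_g^2=d_ga/|a|_g^2$, we may use the residues $a_j$ as variables. We then pass from the residues to the zeros $x_j$ of $u$, and from $(\varphi,\varrho)$ to $(R,\Theta)$. Almost everywhere, the zeros and poles are simple and lie off $\T$.

Call a quantity \emph{local} if, for $i=1$ or $i=2$, it depends only on $(A_i,F_i,\eps_i)$, on $Y$, and on the zeros and poles in $D_i$. We write $\doteq$ for equality up to a product of local factors.

Let $\caB_i$ be the meromorphic function on $\overline D_i$ that has the same zeros and poles as $u$ there, has modulus one on $\T$, and equals $1$ at $1$. It is local. Let $\ell=P\ln|u|$. Then
\begin{align}\label{blaschke}
u=\caB_i\,e^{\ell+i\ell_i^*}\quad\text{on }D_i,
\end{align}
where $\ell_i^*$ is a harmonic conjugate of $\ell$. For $z_l\in D_i$ and a pole $y\in D_i$ it follows that
\[
\zeta_l=\caB_i(z_l)\exp\big(-QPR+iP(\Theta-\arg\caB_i)\big)(z_l),\qquad|b|_g=|\operatorname{Res}_y\caB_i|_g\,e^{-QPR(y)} .
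\]
Thus $F_i$ and $J_i$ are local.

The function $\ln|\caB_i|$ is a signed sum of Dirichlet Green functions. So, by \eqref{blaschke}, the distribution $-\frac1{2\pi}\Delta\ell$ on $\Sigma$ is the sum of the harmonic measures on $\T$ seen from the poles, minus the sum of those seen from the zeros. Hence
\begin{align}\label{green}
\caE(\ell,Pf)=2\pi\sum_j\big(Pf(y_j)-Pf(x_j)\big),\qquad f\in C^\infty(\T).
\end{align}
It remains to transform three factors of the measure.

\emph{The residues.} Take a global conformal coordinate with $o=\infty$. Write $g=e^\sigma|dz|^2$ and $u=\xi\prod_j(z-x_j)/(z-y_j)$. Then $\partial\ln a_j/\partial x_m=1/(x_m-y_j)$, and Cauchy's determinant formula gives
\[
\prod_j\frac{d^2a_j}{|a_j|^2}=\frac{\prod_{j<m}|x_j-x_m|^2|y_j-y_m|^2}{\prod_{j,m}|x_j-y_m|^2}\prod_jd^2x_j=\prod_j\frac{|u'(x_j)|}{|a_j|}\,d^2x_j ,
\]
where the zeros are unordered. From $K_g\,dv_g=-\Delta\sigma\,d^2z$ and the Gauss--Bonnet theorem,
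\[
\frac1{4\pi}\int K_g\ln|u|\,dv_g=2\ln|\xi|+\frac12\sum_j\big(\sigma(y_j)-\sigma(x_j)\big).
\]
Combining the two formulas gives
\[
d^2\xi\prod_j\frac{d_ga_j}{|a_j|_g^2}=e^{\frac1{4\pi}\int K_g\ln|u|\,dv_g}\,\frac{d^2\xi}{|\xi|^2}\prod_j\frac{|du(x_j)|_g}{|a_j|_g}\,dv_g(x_j),
\]
where $|du|_g=e^{-\sigma/2}|u'|$. By \eqref{blaschke} we have $|du(x_j)|_g\doteq e^{\ell(x_j)}$ and $|a_j|_g\doteq e^{\ell(y_j)}$. Using \eqref{green} with $Pf=\ell$, we obtain
\begin{align}\label{first}
d^2\xi\prod_j\frac{d_ga_j}{|a_j|_g^2}\doteq\exp\Big(-\frac2{4\pi}\caE(\ell)+\frac1{4\pi}\int K_g\ell\,dv_g\Big)\frac{d^2\xi}{|\xi|^2}\prod_jdv_g(x_j).
\end{align}

\emph{The field $\varphi$.} At fixed $u$, the substitution $\varphi=R+\sqrt\kappa\,\ell$ is a smooth shift. By the Cameron--Martin theorem we may compute with the formal density $e^{-\caE(P\varphi)/4\pi}$ of $e^{-q_1-q_2}\sm$. The cross term $\caE(\ell,PR)$ is a sum of local terms, by \eqref{green}. Since $Q\sqrt\kappa=1$,
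\begin{align}\label{second}
\lambda(d\varphi)\doteq\exp\Big(-\frac\kappa{4\pi}\caE(\ell)-\frac1{4\pi}\int K_g\ell\,dv_g\Big)\,\sm(dR).
\end{align}

\emph{The field $\varrho$.} On $D_i$ we have $P(\Theta-\arg\caB_i)=P\varrho/\sqrt k+\ell_i^*$, up to a constant. For smooth $\varrho$, Stokes' theorem on the closed surface gives $\sum_i\caE_i(P\varrho,\ell_i^*)=\int_\Sigma d\ell\wedge dP\varrho=0$. Also $\caE_i(\ell_i^*)=\caE_i(\ell)$. Hence
\[
\caE(P\varrho)=k\sum_i\caE_i\big(P(\Theta-\arg\caB_i)\big)-k\,\caE(\ell).
\]
Each difference $\caE_i(P(\Theta-\arg\caB_i))-\caE_0(\Theta-wt)$ extends continuously to distributions and is local. So the Cameron--Martin theorem gives
\begin{align}\label{third}
\lambda'(d\varrho)\doteq\exp\Big(\frac k{4\pi}\caE(\ell)\Big)\,\sm_w(d\Theta).
\end{align}

Because $k=\kappa+2$, the exponentials in \eqref{first}, \eqref{second} and \eqref{third} multiply to one. At fixed $Y$, zeros and poles, the variable $\xi$ now occurs only in $\chi(\oint R+\sqrt\kappa\oint\ell)\,d^2\xi/|\xi|^2$. This integrates to $2\pi Q$.

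We are left with local factors, integrated against $\prod dv_g$ over unordered configurations of $n_i'$ zeros and $n_i$ poles in $D_i$. At fixed $w$, the argument principle imposes the two constraints $n_1'-n_1=w$ and $n_2-n_2'=w$. They are local, and they imply that the total numbers of zeros and poles agree. So the integral is a product of one integral for each disc.
\end{proof}

\subsection{Removing the truncation}
Conditional independence is not preserved under weak limits in general, so we need an estimate. Fix a probability measure $\tilde\sm$ equivalent to $\sm_*$. Let $\caG$ be the law of a pair $x=(\varphi,\varrho)$ of independent circle GFFs, each with an independent standard Gaussian constant added. Let $\bN'$ be the probability measure obtained from $\bN$ by giving $x$ the law $\caG$ and $\xi$ a Gaussian law. Once the constant mode of $\varrho$ is reduced modulo $2\pi\sqrt k$, it is equivalent to $\bN$. In particular \eqref{tracesum} holds $\bN'$-a.s., and each $u^\eps$ has a.s.\ no zero on $\T$.

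\begin{lemma}\label{contiguity}
Let $\eps^n\in(0,1]^2$ converge to $\eps\in[0,1]^2$. If $\tilde\sm(E_n)\to0$, then $\bN'(Y^{\eps^n}\in E_n)\to0$.
\end{lemma}
\begin{proof}
Take $\tau>0$ smaller than each non-zero $\eps_i$. Call a point of $\Pi_i$ \emph{large} if $|b|_g>\max(\tau,\eps_i)$, and \emph{small} if $\eps_i=0$ and $|b|_g\le\tau$. With probability tending to one as $n\to\infty$, we have $u^{\eps^n}=v+s_n(\varphi)$, where
\[
v=\xi+\sum_{\text{large}}f_a,\qquad s_n(\varphi)=\sum_{\text{small},\ |b|_g>\eps_i^n}e^{QP\varphi(y)}f_b .
\]

Let $\Upsilon$ consist of $M_1$, $M_2$, $\xi$, the small points recorded as $(y,b)$, and the large points recorded as $(y,a)$. Then $v$ is a function of $\Upsilon$ alone. Given $x$ and the $M_i$, the large points $(y,a)$ form a Poisson process that is independent of the small points. Its intensity is finite and absolutely continuous with respect to $\sum_iM_i(dy)\,d_ga$. Hence the law of $(x,\Upsilon)$ is absolutely continuous with respect to $\caG\otimes\Lambda$, for some probability measure $\Lambda$.

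Let $\mathcal W=H^{1-r,p'}(\T;\R^2)$, where $p'$ is conjugate to $p$. This space carries $\caG$. Let $G_{\tau,L}$ be the event that $v$ has no zero on $\T$, that $\|x\|_{\mathcal W}\le L$, and that
\begin{align}\label{good}
\|1/v\|_\caA\sum_{\text{small}}e^{QP\varphi(y)}|b|_g\,d(y)^{-1-2\eta}\le\delta ,
\end{align}
where $\delta$ is a small constant fixed below. As $\tau\to0$ we have $v\to u^\eps$ in $\caA$, and the sum tends to zero by \eqref{tracesum}. So $\bN'(G_{\tau,L})\to1$ as $\tau\to0$ and $L\to\infty$.

Fix $\Upsilon$, and let $B$ be the corresponding section of $G_{\tau,L}$. On $B$, the boundary value $Y$ built from $v+s_n$ is $\pi_v(x+K_n(x))$, where
\begin{align*}
K_n(x)&=\Big(-\sqrt\kappa\operatorname{Re}\ln\big(1+\tfrac{s_n(\varphi)}v\big),\ \sqrt k\operatorname{Im}\ln\big(1+\tfrac{s_n(\varphi)}v\big)\Big),\\
\pi_v(\varphi,\varrho)&=\big(\varphi-\sqrt\kappa\ln|v|,\ \arg v+\varrho/\sqrt k\big).
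\end{align*}
The map $K_n$ depends on finitely many linear functionals $P\varphi(y)$. We check the hypotheses of Lemma \ref{ramer} on $B$, with constants that do not depend on $n$, $\tau$ or $\Upsilon$.

By Lemma \ref{trace} and \eqref{good}, $\|s_n/v\|_\caA\le C\delta$. Hence $\|K_n\|_\caA\le C\delta$ and $\|1/(v+s_n)\|_\caA\le C\|1/v\|_\caA$.

The derivative $DK_n$ is a sum of rank one operators, one for each small point in $s_n$. The functional $f\mapsto Pf(y)$ has norm at most $C(\ln(2/d(y)))^{1/2}\le Cd(y)^{-\eta}$ on $H^{1/2}(\T)$. So the trace norm of $DK_n$ is at most
\[
C\sum_{\text{small}}d(y)^{-\eta}e^{QP\varphi(y)}\|f_b/(v+s_n)\|_\caA\le C\delta .
\]

Suppose that $x+K_n(x)=x'+K_n(x')$ with $x,x'\in B$. Then $\varphi-\varphi'$ is a continuous function. The inequality $|e^{t}-e^{t'}|\le|t-t'|(e^{t}+e^{t'})$, the maximum principle and \eqref{good} give
\[
\|\varphi-\varphi'\|_\infty\le C\|1/v\|_\infty\|s_n(\varphi)-s_n(\varphi')\|_\infty\le C\delta\|\varphi-\varphi'\|_\infty .
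\]
For small $\delta$ this forces $\varphi=\varphi'$, and then $x=x'$.

We fix such a $\delta$. Lemma \ref{ramer} gives
\[
\caG\big(x\in B:\ \pi_v(x+K_n(x))\in E_n\big)\le C_L\,\caG(\pi_v^{-1}E_n).
\]
Since $v$ is smooth on $\T$, the image of $\caG$ under $\pi_v$ is absolutely continuous with respect to $\tilde\sm$. So the right-hand side tends to zero. Integrate over $\Lambda$ by bounded convergence, and use the absolute continuity of the law of $(x,\Upsilon)$. This gives $\limsup_n\bN'(Y^{\eps^n}\in E_n)\le1-\bN'(G_{\tau,L})$, and the lemma follows.
\end{proof}

We can now state the Markov property in the form that we need.

\begin{proposition}\label{markov}
There is a function $p_{A_1A_2}\in L^1(\tilde\sm)$ such that \eqref{cut} equals $\int F\,p_{A_1A_2}\,d\tilde\sm$ for all bounded $F$. For any data $A_1,A_1'$ in $D_1$ and $A_2,A_2'$ in $D_2$,
\begin{align}\label{minor}
p_{A_1A_2}\,p_{A_1'A_2'}=p_{A_1A_2'}\,p_{A_1'A_2}\qquad\tilde\sm\text{-a.e.}
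\end{align}
\end{proposition}
\begin{proof}
Fix $0\le f\in C_c(\R)$. If $\eps^n\to\eps$ in $[0,1]^2$, then $Y^{\eps^n}\to Y^\eps$ and $\zeta_l^{\eps^n}\to\zeta_l^\eps$ a.e. We claim that $f(\oint R^{\eps^n})$ also converges in $L^1(\bN)$.

For a bounded function $S$ on $\T$, the set $E=\{\xi:\oint\ln|\xi+S|\le L\}$ has area at most $\pi e^{2L+1}$. Indeed, the mean of $\ln|\xi+S(t)|$ over $E$ is at least the mean of $\ln|\xi|$ over a centred disc of the same area. It follows that
\[
\int f\big(\textstyle\oint R^{\eps^n}\big)\,d^2\xi\le Ce^{2Q\oint\varphi},
\]
and this bound is integrable in the other variables. When those variables are fixed, the integrands are bounded and have a common bounded support in $\xi$. Two applications of dominated convergence prove the claim.

By the claim, Lemma \ref{contiguity} and compactness of $[0,1]^2$, the laws of $Y^\eps$ under $f(\oint R^\eps)\bN$, for $\eps\in(0,1]^2$, have uniformly integrable densities with respect to $\tilde\sm$. Let $F_1,F_2\ge0$ be bounded and continuous. The law of $Y^\eps$ under $f(\oint R^\eps)F_1F_2\bN$ is weakly continuous in $\eps\in[0,1]^2$. By the Dunford--Pettis theorem, it has a density for every $\eps\in[0,1]^2$, and this density is continuous in $\eps$ for the weak topology of $L^1(\tilde\sm)$.

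Give each of the four sets of data in \eqref{minor} its own function $F_i$ and its own truncation parameter. When the four parameters are positive, the corresponding densities satisfy \eqref{minor}, by Proposition \ref{factor}. Each parameter occurs in exactly one factor on each side. We may therefore send the four parameters to zero one at a time. At each step we use weak convergence on the sets where the other two factors are bounded.

As $f$ is arbitrary, it can be removed. By multilinearity the $F_i$ may be complex. Finally, approximate the product over the $\zeta_l$ in \eqref{cut}, in each disc, by bounded continuous functions of smaller modulus. The densities converge in $L^1$, because \eqref{cut} converges absolutely.
\end{proof}

\section{Reflection positivity and the Virasoro algebra}\label{sec:rp}

\subsection{Positivity}

\begin{proposition}\label{positivity}
The kernel \eqref{form} is positive semidefinite.
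\end{proposition}
\begin{proof}
Let $p(A',A)$ be the density given by Proposition \ref{markov} for the correlation function \eqref{form}. Thus $(A',A)=\int p(A',A)\,d\tilde\sm$.

The map $(\phi,u,\rho)\mapsto(\phi\circ\theta,\overline{u\circ\theta},-\rho\circ\theta)$ carries the model for a metric and a set of insertions to the model for their reflections. It sends $(R,\Theta)$ to $(R,-\Theta)$ on $\T$, and $V_{\alpha,n}(z)$ to $V_{\alpha,-n}(\theta z)$.

By Proposition \ref{inversion2}, the substitution $(R,u,\rho)\mapsto(R,1/u,-\rho)$ is also a symmetry. Here we fix the gauge with an even function of $\oint\ln|u|$. This symmetry sends $\Theta$ to $-\Theta$, and $V_{\alpha,n}(z)$ to $V_{\alpha,-n}(z)$.

The composition of the two fixes $Y$ and sends $V_{\alpha,n}(z)$ to $V_{\alpha,n}(\theta z)$. Therefore
\[
p(A',A)=\overline{p(A,A')}\qquad\tilde\sm\text{-a.e.}
\]

For a state $A$, let $A^0$ be the same state with all $n_l$ replaced by $0$. By \eqref{cut}, $p(A^0,A^0)\ge0$ and $|p(A,A)|\le Cp(A^0,A^0)$. Consider a finite family of states that contains $A^0$ whenever it contains $A$. For a.e.\ $Y$ the matrix $(p(A',A)(Y))$ is Hermitian, and it has rank at most one by \eqref{minor}. So it is either positive or negative semidefinite.

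In the second case the entries $p(A^0,A^0)$ vanish. Then all the diagonal entries vanish, and the matrix is zero. Thus the matrix is positive semidefinite a.e., and we integrate over $Y$.
\end{proof}

\subsection{The stress-energy tensor}
Let $\caH$ be the Hilbert space spanned by vectors $[A]$ with inner products \eqref{form}. By \eqref{weyl}, a Weyl transformation supported in $\D$ multiplies $[A]$ by an explicit scalar. For metrics conformal to $|dz|^2$ we divide this scalar out. We obtain vectors $\Psi(z_1,\dots,z_N)$ whose inner products are, up to one positive constant, the flat space correlation functions, with a factor $|z'|^{-4\Delta}$ for each reflected field. These vectors are continuous in the points, by Proposition \ref{corr}.

Set $\Psi(f)=\int f\,\Psi$, for smooth $f$ with compact support in the set of distinct points of $\D\setminus\{0\}$.

\begin{proposition}\label{virasoro}
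There is a subspace $\caD\subset\caH$, containing all the $\Psi(f)$, on which the modes of the stress-energy tensor define two commuting families of operators $L_n,\tilde L_n:\caD\to\caD$. Each family satisfies
\[
[L_n,L_m]=(n-m)L_{n+m}+\tfrac{\bc}{12}(n^3-n)\delta_{n,-m},\qquad(L_nF,F')=(F,L_{-n}F')\quad(F,F'\in\caD).
\]
\end{proposition}
\begin{proof}
We follow the definition of the stress-energy tensor in \cite{KO}. Take distinct points $w_j\in\D$ outside a centred disc that contains the insertions. Choose a metric that is Euclidean on a larger centred disc containing the $w_j$. Near $w_j$ replace it by $|dz+\eps_je_j\,d\bar z|^2$, where $\eps_j\in\C$ and the $e_j$ are radial bumps with small disjoint supports. Call the resulting smeared vector $\Psi_\eps(f)$. It belongs to $\caH$ because Proposition \ref{positivity} allows arbitrary metrics.

The metric on the sphere that occurs in $(\Psi_{\eps'}(f'),\Psi_\eps(f))$ has the form $e^\sigma\psi^*g_0$, with $g_0$ fixed and with $\sigma$ and $\psi$ smooth in $(\eps',\eps)$ \cite[Section 3.1]{KO}. Apply \eqref{diffeo} and \eqref{weyl}, and change variables by $\psi$ in the smearing integrals. All the dependence on $(\eps',\eps)$ then lies in the anomaly and in the test functions. So the inner product is smooth in $(\eps',\eps)$.

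A function with values in a Hilbert space is smooth when its Gram kernel is smooth. Thus $\eps\mapsto\Psi_\eps(f)$ is smooth. Apply one derivative $\partial_{\eps_j}$ or $\partial_{\bar\eps_j}$ for each $j$ at $\eps=0$. With the usual normalization this defines vectors
\[
T(w_1)\cdots T(w_m)\,\tilde T(w_{m+1})\cdots\tilde T(w_{m'})\,\Psi(f)\in\caH,
\]
whose inner products are the smeared stress-energy correlation functions. A factor $T(w)$ in the first argument appears there as $\bar w^{-4}T(\theta w)$.

The derivation of the Ward identities in \cite[Section 3]{KO} uses only \eqref{diffeo}, \eqref{weyl} and differentiability in the insertion points. Here the derivatives in these points fall on the test functions. So, if $\mathcal X$ is a product of fields $T(w_j)$, $\tilde T$ and $V_l(z_l)$, then as distributions in the $z_l$
\begin{multline*}
\langle T(w)\mathcal X\rangle=\sum_j\frac{\bc/2}{(w-w_j)^4}\langle\mathcal X_j\rangle\\+\Big[\sum_j\Big(\frac2{(w-w_j)^2}+\frac{\partial_{w_j}}{w-w_j}\Big)+\sum_l\Big(\frac{\Delta_l}{(w-z_l)^2}+\frac{\partial_{z_l}}{w-z_l}\Big)\Big]\langle\mathcal X\rangle .
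\end{multline*}
The sums over $j$ run over the factors $T(w_j)$, and $\mathcal X_j$ is $\mathcal X$ with that factor removed. The conjugate identity holds for $\tilde T$. In particular, the vectors above are holomorphic in the arguments of $T$ and antiholomorphic in those of $\tilde T$.

Define $L_{n_1}\cdots L_{n_m}\Psi(f)$ by integrating against $\prod_jw_j^{n_j+1}dw_j/2\pi i$ over circles $1>|w_1|>\dots>|w_m|$ that surround the insertions. Define words containing the $\tilde L_n$ in the same way, and let $\caD$ be the span of all these vectors.

Exchanging two adjacent contours and taking residues in the Ward identity gives the commutation relations, as in \cite{Gaw2}. Moving the outermost contour across $\T$ gives $(L_nF,F')=(F,L_{-n}F')$ for words $F$ and $F'$. This identity shows that $L_nF=0$ whenever a linear combination $F$ of words vanishes in $\caH$. So the operators are well defined on $\caD$.
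\end{proof}

\section{Prospects: higher levels}\label{sec:prospects}

We expect Theorem \ref{main} to hold for all $k>2$. The cancellation in Proposition \ref{factor} is algebraic and does not rely on $\kappa<\frac12$. The essential use of that bound is \eqref{tracesum}, which makes $\ln|u|$ and the periodic part of $\arg u$ Cameron--Martin functions on $\T$. For $k>5/2$ the circle meets the $Q$-thick points of the free field. Heuristically, these are the points where the field returns to the tip of the cigar at arbitrarily small scales. The law of $Y$ should then be singular with respect to $\sm_*$, and Lemma \ref{contiguity} would have to be replaced by a different argument.

In the range treated here, it remains to add the fields with non-zero winding, to prove Segal's axioms in higher genus, and to identify the spectrum of $L_0+\tilde L_0$ with the prediction of \cite{DVV}. The proof of Proposition \ref{factor} suggests an approach. In it the zeros and poles of $u$ appear as vortices and antivortices of $\Theta$, as in the sine-Liouville description of the black hole \cite{HS}.

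\section{Appendix}

We record a finite rank case of Ramer's change of variables formula \cite{Ram}. Let $\caG$ and $\mathcal W$ be as in Lemma \ref{contiguity}. The Cameron--Martin space of $\caG$ is $\mathsf H=H^{1/2}(\T;\R^2)$, with an equivalent norm. Its inner product is given by a first order Fourier multiplier, so $|(x,f)_{\mathsf H}|\le C\|x\|_{\mathcal W}\|f\|_\caA$.

\begin{lemma}\label{ramer}
Let $K(x)$ be a $C^1$ function of finitely many continuous linear functionals of $x\in\mathcal W$. Suppose that it is defined on an open set and takes values in pairs of real elements of $\caA$. Let $B$ be a Borel set on which $\mathcal T=\mathrm{Id}+K$ is injective and
\[
\|x\|_{\mathcal W}\le L,\qquad\|K(x)\|_\caA\le1,\qquad\|DK(x)\|_{\mathrm{trace}}\le\tfrac12 ,
\]
where the trace norm is taken on $\mathsf H$. Then $\caG(B\cap\mathcal T^{-1}E)\le C_L\,\caG(E)$ for all Borel sets $E$, with $C_L$ depending only on $L$.
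\end{lemma}
\begin{proof}
Let $\mathsf H_0\subset\mathsf H$ be the span of the vectors that represent the given functionals. Decompose $x=x_0+x_1$ into independent parts, with $x_0\in\mathsf H_0$. Then $\mathcal T$ has the form $(x_0,x_1)\mapsto(x_0+K_0(x_0),\,x_1+K_1(x_0))$. Apply the Cameron--Martin theorem in $x_1$ and the area formula in $x_0$. This gives
\[
\int_{B\cap\mathcal T^{-1}E}|\det(\mathrm{Id}+DK)|\,e^{-(x,K(x))_{\mathsf H}-\frac12\|K(x)\|_{\mathsf H}^2}\,d\caG=\int_E\#\big(B\cap\mathcal T^{-1}\{x'\}\big)\,\caG(dx')\le\caG(E).
\]
On $B$ the determinant has modulus at least $1-\|DK\|_{\mathrm{trace}}\geq\frac12$, and the exponent is bounded in terms of $L$.
\end{proof}

\end{document}
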